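\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{conj}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\F}{\mathbb F_p}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbf P}
\newcommand{\Q}{\mathbf Q}
\newcommand{\g}{\mathfrak g}
\newcommand{\Av}{\mathcal A}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Span}{span}
\DeclareMathOperator{\col}{col}
\DeclareMathOperator{\row}{row}

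\title[Global universality of rational canonical forms]{Global Universality of Rational Canonical Forms for Random Graphs, Symmetric Matrices and Sparse Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the asymptotic law of the entire rational canonical form, at irreducible polynomials of all degrees at once, for random symmetric, alternating and unrestricted matrices over $\F_p$, with $p$ odd in the first two cases. The entries are independent, may have different laws, and may be random with probability as small as $n^{-\gamma}$, where $\gamma=\gamma(p)>0$. Under a nondegeneracy condition, the conjugacy class is within $\exp(-n^\gamma/20)$ in total variation of the class of a uniform matrix of the same symmetry type and trace. For example, the characteristic polynomial of a random graph is irreducible modulo an odd prime $p$ with probability asymptotic to $n^{-1}\prod_{i\ge1}(1-p^{-2i})$.

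The proof uses the polynomial Freiman--Ruzsa theorem to show that a new column, read in a random basis, has nearly full entropy. A recursion that removes one row and column at a time then turns this into convergence in total variation.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Main results}

Fix a prime $p$. We consider three spaces $\g_n$ of $n\times n$ matrices over $\F$, each with a group $G_n$ acting by conjugation. In the \emph{general case}, $\g_n=\Mat_n(\F)$ and $G_n=\GL_n(\F)$. In the two \emph{orthogonal cases}, $p$ is odd, $\g_n$ is the space $\Sym_n(\F)$ of symmetric matrices or the space $\Alt_n(\F)$ of alternating matrices, and $G_n=\mathrm O_n=\{g:g^{\top}g=I\}$.

We write $[A]$ for the $G_n$-orbit of $A$. It determines the rational canonical form of $A$, that is, the primary partitions $\lambda^{(F)}(A)$ at all monic irreducible $F\in\F[t]$.

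A random element of $\F$ is \emph{$\alpha$-balanced} if no value has probability above $1-\alpha$. We call a random matrix in $\g_n$ $\alpha$-balanced if its entries are independent apart from the symmetry, and its off-diagonal entries are $\alpha$-balanced. The entries may have different laws, and the diagonal may be nonrandom.

Shen \cite{Shen} found the sharp sparsity threshold for universality of $\lambda^{(F)}$ at finitely many fixed polynomials $F$, in the general case. These polynomials typically account for $O(1)$ of the $n$ dimensions. Nearly all of the rational canonical form lies at polynomials of degree comparable to $n$. Our main theorem covers every degree and all three symmetry types.

\begin{theorem}\label{thm:main}
For every prime $p$ there are $\gamma>0$ and $n_0$ with the following property. Let $n\ge n_0$, and let $A_n\in\g_n$ be $n^{-\gamma}$-balanced. Assume one of the following.
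\begin{enumerate}
\item[(i)] We are in the general case, or the squares of the off-diagonal entries are also $n^{-\gamma}$-balanced. Given $A_n$, let $U_n$ be uniform in $\{U\in\g_n:\tr U=\tr A_n\}$.
\item[(ii)] We are in an orthogonal case, and the squares of the off-diagonal entries are nonrandom. Given $A_n$, let $U_n$ be uniform in $\{U\in\g_n:\tr U=\tr A_n,\ \tr U^2=\tr A_n^2\}$.
\end{enumerate}
Then the laws of the orbits satisfy
\[
d_{\mathrm{TV}}\bigl([A_n],[U_n]\bigr)\le\exp(-n^\gamma/20).
\]
\end{theorem}

\begin{remark}
Part (i) includes matrices with entries $0,1$. Part (ii) includes symmetric sign matrices and the skew adjacency matrices of random tournaments. The trace conditions cannot be dropped, because $\tr A_n$, and in (ii) also $\tr A_n^2$, can be nonrandom. If the diagonal entries in (i) are also $n^{-\gamma}$-balanced, then $\tr A_n$ is within $\exp(-\Omega(n^{1-\gamma}))$ of uniform, so $[A_n]$ is close to the orbit of an unconditioned uniform matrix.
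\end{remark}

For graphs we obtain a prime polynomial theorem. Put $c_p:=\prod_{i\ge1}(1-p^{-2i})$.

\begin{cor}\label{cor:graphs}
Let $p$ be odd. Consider a random graph on $n$ vertices whose edges are present independently, with probabilities in $[n^{-\gamma},1-n^{-\gamma}]$. Let $\chi_n\in\F[t]$ be the characteristic polynomial of its adjacency matrix. For every set $\mathcal F$ of squarefree monic polynomials of degree $n$ with no $t^{n-1}$ term,
\[
\P(\chi_n\in\mathcal F)=c_p\,\frac{|\mathcal F|}{p^{n-1}}+O\bigl(e^{-n^\gamma/20}\bigr).
\]
In particular, $\chi_n$ is irreducible with probability $(c_p+o(1))/n$, and squarefree with probability $(1-p^{-1})c_p+o(1)$.
\end{cor}

This applies to $G(n,1/2)$, to $G(n,n^{-\gamma})$, and to an arbitrary fixed graph in which each pair of vertices is flipped with probability $n^{-\gamma}$.

\subsection{Relation to previous work and proof strategy}

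For uniform matrices, generating functions describe both the small and the large factors of the characteristic polynomial; see Fulman \cite{Fulman} and Hansen--Schmutz \cite{HS}. Luh--Meehan--Nguyen \cite{LMN} proved universality results for divisibility by a fixed polynomial. They conjectured that statistics such as the degrees of all the irreducible factors are universal for matrices with i.i.d.\ entries \cite[Section 11]{LMN}. The surjection moment method of Wood \cite{Wood} and Sawin--Wood \cite{SW} treats fixed polynomials, as in Cheong--Yu \cite{CY}. Lee \cite{Lee} and Shen \cite{Shen} took it to the sharp sparsity threshold. Eberhard \cite{Eb} used the full factorization modulo fixed primes for entries that are exactly uniform modulo those primes. For symmetric matrices, Ferber--Jain--Sah--Sawhney \cite{FJSS} studied ranks modulo $p$. Lvov--Van Werde \cite{LVW} computed module statistics in an invariant symmetric model, and predicted that they are universal.

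The obstacle at large degree is a shortage of randomness in a single row. The characteristic polynomial can take $p^n$ values, while a row of zeros and ones can take only $2^n$, and a sparse row has far less entropy still. Exposing one row with the others fixed therefore cannot give equidistribution. We get around this in three steps.

First, let $g$ be uniform in $G_n$, and let $x$ be a new random column. We show that $gx$ has nearly full entropy given $gAg^{-1}$. Resampling a few entries of $x$ changes $gx$ by a sum of multiples of the vectors $ge_i$. Each of these inherits entropy from the whole of $A$, even modulo a large subspace. By the polynomial Freiman--Ruzsa theorem of Gowers--Green--Manners--Tao \cite{GGMT}, the entropy of such sums must grow until it is nearly full.

Second, we expand invariant functions in characters of $\g_n$ and separate the frequencies by rank. Low ranks are handled by a direct count, related to Wood's analysis of codes \cite{Wood}. High ranks are damped by averaging over a uniform row and column, outside a very small set. The first step shows that our matrix avoids that set.

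Third, we remove the last row and column and keep four independent copies of them as marked vectors. A test that separates $A$ from the uniform model yields a test for the marked matrix with twice the advantage. Iterating this contradicts the entropy bound.

The order of the argument, entropy growth followed by a spectral estimate, is that of Bourgain--Gamburd \cite{BGam}. We also use Montanari's pinning argument \cite{Mon} and a form of Tao's entropic Balog--Szemer\'edi--Gowers lemma \cite{Tao}, both of which we reprove.

\subsection{The sparsity threshold}

Our exponent $\gamma$ is small, of order $p^{-3}$, and we do not reach the threshold of \cite{Shen}. We expect that threshold to govern the entire rational canonical form.

\begin{conj}
Suppose all entries of $A_n\in\Mat_n(\F)$ are independent and $\alpha_n$-balanced, where $n\alpha_n-\log n\to+\infty$. Then $d_{\mathrm{TV}}([A_n],[U_n])\to0$ for uniform $U_n\in\Mat_n(\F)$.
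\end{conj}

The examples with zero rows in \cite{Lee,Shen} show that this hypothesis could not be weakened.

\subsection{Organization of the paper}

Section \ref{sec:prelim} introduces marked matrices and collects facts about orbits and entropy. Section \ref{sec:proof} begins with a bordering theorem and deduces Theorem \ref{thm:main}(i) from it. We then prove the entropy and Fourier estimates behind the bordering theorem. The last subsection treats Theorem \ref{thm:main}(ii) and Corollary \ref{cor:graphs}.

\section{Preliminaries}\label{sec:prelim}

Entropy $H$ and mutual information $I$ are taken in base $p$, while $\log$ is the natural logarithm. For random elements $Z,W$ of a finite $\F$-vector space, put
\[
d[Z;W]:=H(Z'-W')-\tfrac12H(Z)-\tfrac12H(W),
\]
where $Z',W'$ are independent copies of $Z,W$. We use the following case of \cite[Theorem 1.3]{GGMT}.

\begin{theorem}[Gowers--Green--Manners--Tao]\label{thm:PFR}
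There is $C_p=O(p^3)$, with $C_p\ge1$, such that for every such $Z$ there is a subspace $V$ with $d[Z;U_V]\le C_p\,d[Z;Z]$. Here $U_V$ is uniform on $V$.
\end{theorem}

Fix
\begin{gather*}
a:=\frac1{8C_p},\qquad \gamma:=\frac a{200},\qquad \alpha:=n^{-\gamma},\qquad \eta:=e^{-n^\gamma/2},\\
k:=2\lceil n^{2\gamma}\rceil,\qquad r:=\lfloor n^{1-8\gamma}\rfloor,\qquad \Lambda:=n^{1-20\gamma}.
\end{gather*}
Throughout, $n$ is large in terms of $p$, implied constants depend only on $p$, and $m\in[n/2,n]$. Let $\psi(z):=e^{2\pi iz/p}$. If $\xi$ is $\beta$-balanced, then an independent copy differs from it with probability at least $\beta$. Hence there is $\kappa=\kappa(p)>0$ with
\begin{equation}\label{eq:bias}
|\E\psi(\xi)|\le e^{-\kappa\beta}.
\end{equation}

\begin{lemma}\label{lem:BSG}
Let $Z,Z'$ be possibly dependent random vectors with the same law, and put
\[
\Delta:=2\bigl(H(Z+Z')-H(Z)\bigr)+3I(Z;Z').
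\]
There is a subspace $V$, depending on $Z$, such that
\[
H(Z'\bmod V\mid Z)\le\frac{\Delta}{4a},\qquad \E\dim V\le H(Z)+\frac{\Delta}{4a}.
\]
\end{lemma}

\begin{proof}
Let $Z''$ be a conditionally independent copy of $Z'$ given $Z$. Each of the pairs $(Z',Z'')$ and $(Z+Z',Z+Z'')$ determines $Z'-Z''$, and together they determine $(Z,Z',Z'')$. By submodularity,
\[
H(Z'-Z'')+3H(Z)-2I(Z;Z')\le2H(Z)+2H(Z+Z').
\]
So $H(Z'-Z''\mid Z)-H(Z'\mid Z)\le\Delta$. Apply Theorem \ref{thm:PFR} to each conditional law $W$ of $Z'$ given $Z$. We have
\[
d[W;U_V]=H(W\bmod V)+\tfrac12(\dim V-H(W)),\qquad H(W)\le H(W\bmod V)+\dim V.
\]
Thus $H(W\bmod V)$ and $\dim V-H(W)$ are both at most $2d[W;U_V]$. Now average over $Z$.
\end{proof}

\begin{defi}
A \emph{marked matrix} of size $m$ with $K$ marks is a triple $z=(A,X,Y)$ with $A\in\g_m$ and $X,Y\in\F^{m\times K}$. In the orthogonal cases we require $Y=X$. The group $G_m$ acts by
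\[
g\cdot(A,X,Y)=(gAg^{-1},\,gX,\,g^{-\top}Y),
\]
and \emph{invariant} refers to this action.

A random marked matrix is \emph{balanced} if the diagonal of $A$ is nonrandom, and all other entries of $A,X,Y$ are $\alpha$-balanced and independent apart from the imposed symmetries. It is \emph{regular} if, in the orthogonal cases, the squares of these entries are $\alpha$-balanced as well. Its \emph{reference measure} $u$ is uniform on the marked matrices with the same $m$, $K$ and $\tr A$. We write $\|\cdot\|$ for the norm in $L^2(u)$.
\end{defi}

Suppose that $X$ and $Y$ each have independent columns. By Witt's theorem, the orbit of $(X,Y)$ consists of all such pairs with the same Gram matrix $Y^\top X$. In the general case this is elementary, and it also holds when $X$ and $Y$ have different numbers of columns.

\begin{lemma}\label{lem:witt}
Let $X$ and $Y$ have $K$ independent columns each. Append $d$ further vectors, each to $X$ or to $Y$ (to both, in the orthogonal cases), keeping the columns independent. If $K+d\le m/4$, then the orbit of the new $d$-tuple under the stabilizer of $(X,Y)$ has at least $p^{d(m-K-d-1)}$ elements.
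\end{lemma}

\begin{proof}
We count tuples with the prescribed Gram matrix, one vector at a time. Each vector must satisfy fewer than $K+d$ linear equations and avoid at most $p^{K+d}$ vectors. In the orthogonal cases it must also satisfy one quadratic equation. The quadratic form has rank at least $m/2$ on the affine space in question, so by Gauss sums this equation holds for a proportion $1/p+O(p^{-m/4})$ of its points. There remain at least $p^{m-K-d-1}$ choices.
\end{proof}

Call $A\in\g_m$ \emph{tame} if $\F^m$, with $t$ acting through $A$, is generated by $k$ elements as an $\F[t]$-module. Equivalently, every eigenspace of $A$ over $\overline{\mathbb F}_p$ has dimension at most $k$.

\begin{lemma}\label{lem:tame}
The orbit of a tame matrix has at least $p^{-(k+1)m}|\g_m|$ elements. A balanced matrix is tame with probability at least $1-\exp(-n^{3\gamma}/2)$.
\end{lemma}

\begin{proof}
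A tame matrix commutes with at most $p^{km}$ matrices, and $|G_m|\ge p^{-m}|\g_m|$. This gives the first claim.

For the second we use Odlyzko's bound \cite{Odl} and the watch list idea of Nguyen--Wood \cite{NW}. Expose the leading principal submatrices $A^{(1)},A^{(2)},\ldots$ in order. For each $\lambda$, the corank of $A^{(i)}-\lambda I$ rises by at most one at each step. It rises from $c$ to $c+1$ only if the new column lies in the old column space, which has codimension $c$. This has conditional probability at most $(1-\alpha)^c$, since $c$ coordinates are then determined by the others.

Put $l=k/2$. If $A$ is not tame, then for some $\lambda$ there are $l$ rises from coranks at least $l$. There are at most $m^l$ choices of times. At the first of these times, $\lambda$ is one of at most $m$ eigenvalues of the submatrix already exposed. The probability is therefore at most $m^{l+1}e^{-\alpha l^2}$.
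\end{proof}

Call $(X,Y)$ \emph{spread} if every nontrivial linear combination of the columns of $X$, and of the columns of $Y$, has at least $\alpha n/8$ nonzero entries.

\begin{lemma}\label{lem:gram}
Let $K\le n^\gamma$. Balanced marks are spread with probability at least $1-e^{-\sqrt n}$. If they are regular, then every invariant function $h\ge0$ of the marks satisfies
\[
\E[h(X,Y);\ (X,Y)\text{ spread}]\le(1+e^{-\sqrt n})\,\E_uh.
\]
\end{lemma}

\begin{proof}
A fixed nontrivial combination has independent $\alpha$-balanced coordinates. The first claim follows from Chernoff's inequality and a union bound.

A nonzero linear functional of $Y^\top X$ is a sum of $m$ independent terms, one for each row. If it involves a product of two different entries, then each term is $\alpha^2/4$-balanced. Indeed, resampling these two entries gives a nonzero second difference with probability at least $\alpha^2$. Otherwise the functional involves only squares, and each term is $\alpha$-balanced by regularity. By \eqref{eq:bias} and Fourier inversion, all values of the Gram matrix are equally likely up to a factor $1+O(e^{-n^{3/4}})$. The same holds under $u$, also after discarding the pairs with dependent columns. On the remaining pairs, $h$ is a function of the Gram matrix.
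\end{proof}

\section{Proof of the main results}\label{sec:proof}

\subsection{The bordering theorem}

Split off the last $j$ coordinates of a balanced marked matrix $z$:
\[
A=\begin{pmatrix}A'&x\\ \pm y^\top&D\end{pmatrix},\qquad
X=\begin{pmatrix}X'\\X''\end{pmatrix},\qquad
Y=\begin{pmatrix}Y'\\Y''\end{pmatrix}.
\]
The sign is negative only in the alternating case. We call $z'=(A',X',Y')$ the \emph{interior}, $b=(x,y)$ the \emph{border}, and $c=(D,X'',Y'')$ the \emph{corner}. These three are independent. Define
\[
\Av_jf(z'):=\E_{b,c}\,f(z',b,c),
\]
where $b$ is \emph{uniform} and $c$ keeps its given law. If $f$ is invariant, then $\Av_jf$ is invariant under $G_{m-j}$.

\begin{theorem}[Bordering]\label{thm:border}
Let $z$ be a balanced marked matrix of size $m$ with $K\le n^\gamma$ marks.
\begin{enumerate}
\item[(a)] If $m\ge2n/3$ and $E$ is an invariant set with $u(E)\le p^{-r/10}$, then $\P(z\in E)\le\eta$.
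\item[(b)] Suppose $m\ge3n/4$ and $z$ is regular. Let $f\ge0$ be invariant with $\|f\|\le1$. Then there is an event $\mathcal G$ such that
\[
\P(\mathcal G^c)\le2\eta,\qquad \E[\Av_1f(z');\mathcal G]\le1+2\eta.
\]
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}(i), assuming Theorem \ref{thm:border}]
By conditioning, we may assume that the diagonal of $A_n$ is nonrandom. Let $L=\lfloor n^\gamma/4\rfloor$ and $z_0=A_n$. Form $z_{\ell+1}$ by taking the interior $z_\ell'$ of $z_\ell$, with $j=1$, and appending four independent copies of the border of $z_\ell$ as new marks. For $\ell\le L$, the marked matrix $z_\ell$ is balanced and regular, of size $n-\ell$, with $4\ell$ marks. Let $u_\ell$ be its reference measure.

Let $E$ be invariant with $\varepsilon:=\P(A_n\in E)-u_0(E)\ge0$. We construct invariant functions $\varphi_\ell$ such that
\begin{equation}\label{eq:test}
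\E_{u_\ell}e^{\varphi_\ell}\le1,\qquad \max\varphi_\ell\le2^\ell n.
\end{equation}
Write $\mu_\ell:=\E\varphi_\ell(z_\ell)$. Start with $\varphi_0=\varepsilon(\mathbf 1_E-u_0(E))-\varepsilon^2/8$. It satisfies \eqref{eq:test} by Hoeffding's lemma, and $\mu_0=7\varepsilon^2/8$. Given $\varphi_\ell$, put $\Phi:=\Av_1e^{\varphi_\ell/2}$ and
\[
\varphi_{\ell+1}(z',b_1,\ldots,b_4):=\sum_{i=1}^4\Bigl(\tfrac12\E_c\,\varphi_\ell(z',b_i,c)-\log\bigl(\Phi(z')+\eta\bigr)\Bigr).
\]
By Jensen's inequality, the exponential of the $i$th summand has mean at most one over uniform $b_i$, for every $z'$. This gives the first part of \eqref{eq:test}. The second follows from $\max\varphi_0\le1$ and $\max\varphi_{\ell+1}\le2\max\varphi_\ell+2n^\gamma$.

Apply Theorem \ref{thm:border}(b) to $f=e^{\varphi_\ell/2}$. We bound $\log(\Phi+\eta)$ by $\Phi+\eta-1$ on $\mathcal G$, and by $2^\ell n$ elsewhere. This gives
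\[
\mu_{\ell+1}=2\mu_\ell-4\,\E\log\bigl(\Phi(z'_\ell)+\eta\bigr)\ge2\mu_\ell-28\eta\,2^\ell n.
\]
Therefore $2^{-L}\mu_L\ge\mu_0-14L\eta n$.

On the other hand, $u_L(\varphi_L>n)\le e^{-n}$ by \eqref{eq:test}. So Theorem \ref{thm:border}(a) gives $\mu_L\le n+\eta2^Ln$. We conclude that
\[
\tfrac78\varepsilon^2\le n2^{-L}+15L\eta n,
\]
and hence $\varepsilon\le\exp(-n^\gamma/20)$.
\end{proof}

\subsection{The entropy of a column in a random basis}

The first ingredient of Theorem \ref{thm:border} compares balanced marks with uniform ones.

\begin{prop}[Domination]\label{prop:dom}
Let $(A,X,Y)$ be balanced, with $K\le n^{1/4}$ marks. Let $(X^u,Y^u)$ be uniform marks independent of $A$. Every invariant function $0\le f\le1$ satisfies
\[
\E f(A,X,Y)\le p^{2K\Lambda}\,\E f(A,X^u,Y^u)+\eta/10.
\]
\end{prop}

Let $g$ be uniform in $G_m$ and independent of $(A,X,Y)$. Put $T:=gAg^{-1}$, and fix a column $x$ of $X$. A \emph{move} is a pair $(i,\xi)$, where $i$ is uniform in $[m]$ and, given $i$, the variable $\xi$ has the $\P$-law of $x_i$. Moves are independent of each other and of $(A,X,Y,g)$. The \emph{increment} of a move is $(\xi-x_i)ge_i$. We write $\Sigma_N$ for a sum of $N$ increments.

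Set
\[
R:=\lceil n^\gamma\rceil,\qquad \theta:=n^{-22\gamma},\qquad \lambda_0:=\alpha^2\theta/\log p.
\]
Let $\Q$ be $\P$ conditioned on an event that is determined by $(A,X,Y,g)$ and has probability at least $2^{-R}$. In the next two lemmas, entropies and expectations are taken under $\Q$.

An \emph{observation} is a function $S$ of $(A,X,Y,g)$ and finitely many moves which determines $T$ and $x$. Its \emph{cost} is $H(S\mid T)$. Whenever we condition $\Sigma_N$ on $S$, the moves in $\Sigma_N$ are different from those used by $S$.

\begin{lemma}[One move]\label{lem:one}
Let $S$ have cost at most $n^{8/5}$, and let $V\subseteq\F^m$ be a subspace determined by $S$. Then
\[
H(\Sigma_1\bmod V\mid S)\ge\lambda_0(\E\codim V-\theta n).
\]
\end{lemma}

\begin{proof}
Put $q=\codim V$. Choose a surjection $\pi:\F^m\to\F^q$ with kernel $V$, as a function of $S$, and let $\Xi=\pi g$. We condition on the move and use that $\xi\ne x_i$ with probability at least $\alpha$, whatever the value of $x_i$. This gives
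\begin{equation}\label{eq:columns}
H(\Sigma_1\bmod V\mid S)\ge\frac\alpha m\sum_{i=1}^mH(\Xi e_i\mid S)\ge\frac\alpha nH(\Xi\mid S).
\end{equation}

The pair $(S,\Xi)$ confines $A$ to the set
\[
\mathcal S=\{A:\ Ah=hT\text{ and }\Xi h=\pi\text{ for some }h\in\GL_m(\F)\},
\]
as one sees by taking $h=g^{-1}$. We claim that, for fixed $T,\pi,\Xi$ with $T$ tame,
\begin{equation}\label{eq:compatible}
\P(A\in\mathcal S)\le p^{km}e^{-\alpha q(q-1)/2}.
\end{equation}
Choose a set $J$ of $q$ indices at which the columns of $\Xi$ are independent. Fix all entries of $A$ outside $J\times J$. The rows outside $J$ are then known, and $h$ satisfies the linear equations
\[
\Xi h=\pi,\qquad e_i^\top Ah=e_i^\top hT\quad(i\notin J).
\]
A solution of the homogeneous system has its columns in $\ker\Xi$, so it is determined by the matrix $\bar h$ of its rows outside $J$. The remaining equations read $\tilde A\bar h=\bar hT$ for a fixed square matrix $\tilde A$. Thus $\bar h$ is a homomorphism from a module with $k$ generators, and there are at most $p^{km}$ solutions. Each invertible $h$ determines $A=hTh^{-1}$. Each value of the $J\times J$ block has probability at most $(1-\alpha)^{q(q-1)/2}$. This proves \eqref{eq:compatible}.

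Call an orbit \emph{good} if it is tame and has $\P$-probability at least $p^{-(k+2)m}$. By Lemma \ref{lem:tame} there are at most $p^{(k+1)m}$ tame orbits, and
\[
\Q([A]\text{ is not good})\le2^R\bigl(p^{-m}+e^{-n^{3\gamma}/2}\bigr)\le1/n.
\]
Under $\P$, the law of $A$ given $T$ is its law given its orbit. So for good orbits,
\[
\P(A\in\mathcal S\mid T)\le p^{(2k+2)m}e^{-\alpha q(q-1)/2}.
\]
For every value $w$ of $(S,\Xi)$, with associated set $\mathcal S_w$, we have
\[
\Q(w\mid T)\le2^R\,\P(A\in\mathcal S_w\mid T)\,\frac{\P(T)}{\Q(T)}.
\]
Take $-\log_p$ and average under $\Q$. Since relative entropy is nonnegative,
\[
H(S,\Xi\mid T)\ge\frac{\alpha}{2\log p}\,\E q^2-O(kn).
\]
Subtract the cost of $S$, and use \eqref{eq:columns} together with $q^2\ge2\theta nq-\theta^2n^2$. We obtain
\[
H(\Sigma_1\bmod V\mid S)\ge\lambda_0(\E q-\theta n/2)-O(n^{3/5}).
\]
The lemma follows because $\lambda_0\theta n$ has order $n^{1-46\gamma}$.
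\end{proof}

\begin{lemma}[Many moves]\label{lem:many}
Let $N$ be the largest power of two not exceeding $n^{1/4}$. If $S$ has cost at most $n^{3/2}$, then $H(\Sigma_N\mid S)\ge m-3\theta n$.
\end{lemma}

\begin{proof}
Define $\lambda_{i+1}=\lambda_i+a\lambda_i(1-\lambda_i)$ and $\delta_i=\theta n+2i\sqrt n/\lambda_0$. We show by induction on $i\le\log_2N$ that
\begin{equation}\label{eq:growth}
H(\Sigma_{2^i}\bmod V\mid S)\ge\lambda_i(\E\codim V-\delta_i)
\end{equation}
whenever $S$ has cost at most $n^{8/5}-2in^{3/2}$ and determines $V$. The case $i=0$ is Lemma \ref{lem:one}.

Let $S,V$ be as in the statement for $i+1$, and put $q=\E\codim V-\delta_i$. Let $Z_1,Z_2,\ldots$ be copies of $\Sigma_{2^i}\bmod V$ formed from disjoint sets of new moves. They are exchangeable given $S$. Hence the numbers $H(Z_{t+1}\mid S,Z_1,\ldots,Z_t)$ decrease in $t$, and they lie in $[0,n]$. For some $t<\lceil\sqrt n\rceil$, the observation $S'=(S,Z_1,\ldots,Z_t)$ therefore satisfies
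\[
I_0:=I(Z_{t+1};Z_{t+2}\mid S')\le\sqrt n.
\]
Put $h=H(Z_{t+1}\mid S')$, $h'=H(Z_{t+1}+Z_{t+2}\mid S')$ and $\Delta=2(h'-h)+3I_0$.

Apply Lemma \ref{lem:BSG} for each value of $S'$. We obtain a subspace $V'\supseteq V$, determined by $S''=(S',Z_{t+1})$, such that
\[
H(Z_{t+2}\bmod V'\mid S'')\le\frac\Delta{4a},\qquad \E\dim(V'/V)\le h+\frac\Delta{4a}.
\]
The costs of $S'$ and $S''$ exceed that of $S$ by at most $2n^{3/2}$. The induction hypothesis for $(S',V)$ and $(S'',V')$ gives
\[
h\ge\lambda_iq,\qquad \frac\Delta{4a}\ge\lambda_i\Bigl(q-h-\frac\Delta{4a}\Bigr).
\]
Since $\Delta\ge0$ and $\lambda_i\le1$, it follows that $\Delta\ge2a\lambda_i(q-h)$. Hence
\[
h'\ge(1-a\lambda_i)h+a\lambda_iq-\tfrac32I_0\ge\lambda_{i+1}q-2\sqrt n.
\]
As $H(\Sigma_{2^{i+1}}\bmod V\mid S)\ge h'$, this completes the induction.

The ratio $\lambda_i/(1-\lambda_i)$ grows by a factor of at least $1+a\ge2^a$ at each step. For $2^i=N$, we get $1-\lambda_i\le N^{-a}/\lambda_0=O(n^{-26\gamma})$, which is at most $\theta$. Also $\delta_i\le2\theta n$. Now take $V=0$ in \eqref{eq:growth}.
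\end{proof}

Lemma \ref{lem:many} holds after conditioning on a rare event. This allows us to turn it into a pointwise bound with a very small exceptional probability.

\begin{proof}[Proof of Proposition \ref{prop:dom}]
List the columns of $gX$ and, in the general case, those of $g^{-\top}Y$, as $v_1,\ldots,v_{K'}$, where $K'\le2K$. Fix $t$, put $S_0=(T,v_1,\ldots,v_{t-1})$, and let
\[
E_t=\{v:\P(v_t=v\mid S_0)>p^{\Lambda-m}\}.
\]
This set is determined by $S_0$ and has at most $p^{m-\Lambda}$ elements. We claim that
\begin{equation}\label{eq:rare}
\P(v_t\in E_t)\le2^{1-R}.
\end{equation}
Transposing if necessary, we may assume that $v_t=gx$ for a column $x$ of $X$. We may also assume that the probability is at least $2^{-R}$. Let $\Q$ be $\P$ conditioned on $gx\in E_t$.

Take $R$ blocks of $N$ moves, with sums $\Sigma^{(1)},\ldots,\Sigma^{(R)}$. By Lemma \ref{lem:many} and the chain rule, their joint entropy under $\Q$ given $(S_0,x,gx)$ is at least $R(m-3\theta n)$. Let $\mathcal B$ be the event that
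\[
gx+\sum_{i\in J}\Sigma^{(i)}\in E_t\quad\text{for some nonempty }J\subseteq[R].
\]
On $\mathcal B$, the tuple of sums has at most $2^Rp^{Rm-\Lambda}$ possible values. The joint entropy is therefore at most $1+Rm-\Q(\mathcal B)(\Lambda-R)$, and
\[
\Q(\mathcal B)\le\frac{3R\theta n+1}{\Lambda-R}=o(1).
\]

The $RN$ positions of the moves are distinct with probability $1-o(1)$. Condition on this. For $J\subseteq[R]$, let $x_J$ be obtained from $x$ by replacing $x_i$ with $\xi$ for each move $(i,\xi)$ in the blocks indexed by $J$. Then $gx_J=gx+\sum_{i\in J}\Sigma^{(i)}$. Under $\P$, exchanging the old and new values in a block preserves the joint law, and it does not affect $g$ or $S_0$. So the $2^R$ disjoint events
\[
\{J\text{ is the only subset of }[R]\text{ with }gx_J\in E_t\}
\]
have the same probability. For $J=\emptyset$, this probability is at least $\frac12\P(v_t\in E_t)$. This proves \eqref{eq:rare}.

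Outside an event of probability $2K\cdot2^{1-R}\le\eta/10$, the tuple $(v_1,\ldots,v_{K'})$ therefore takes a value whose conditional probability given $T$ is at most $p^{K'(\Lambda-m)}$. Since $f(A,X,Y)=f(T,gX,g^{-\top}Y)$, the proposition follows.
\end{proof}

\subsection{Fourier estimates}

Fix the marks. A function on the matrices in $\g_m$ of a given trace expands in the characters $A\mapsto\psi(\tr BA)$, where $B$ ranges over $\g_m$ modulo the scalar matrices in $\g_m$. Call a frequency \emph{low} if it has a representative of rank at most $r$. This representative is unique, because $2r<m$.

Write $f=f_{\le}+f_>$, where $f_\le$ collects the low frequencies. The two parts are orthogonal. If $f$ is real and invariant, then so are both parts.

\begin{lemma}[High rank]\label{lem:high}
Let $f$ be invariant, and let $1\le j\le n^{1/4}$ and $K\le n^{1/4}$. Then, with respect to the reference measure of the interior,
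\[
\|\Av_jf_>\|^2\le p^{-jr/2}\|f\|^2.
\]
\end{lemma}

\begin{proof}
Averaging over a uniform border keeps exactly the block diagonal frequencies. The Fourier weight at $B$, averaged over uniform marks, is invariant under conjugation of $B$. Hence
\[
\E_u|\E_bf_>|^2\le\|f\|^2\max_{B\text{ not low}}\P_g(gBg^{-1}\text{ is block diagonal}).
\]

If $B$ is not low, then each of its eigenspaces over $\overline{\mathbb F}_p$ has dimension at most $m-r$. For an eigenvalue $\lambda$ with $\lambda I\in\g_m$, this is the definition. Any other eigenspace has dimension at most $m/2$, since a Galois conjugate of $\lambda$, or $-\lambda$ in the alternating case, has an eigenspace of the same dimension.

Let $Z$ consist of the last $j$ columns of $g^{-1}$. If $gBg^{-1}$ is block diagonal, then $BZ=ZM$ for one of $p^{j^2}$ matrices $M$. Triangularizing $M$ shows that this equation has at most $p^{j(m-r)}$ solutions. By Lemma \ref{lem:witt}, $Z$ is uniform on a set of size at least $p^{j(m-j-1)}$. The probability above is thus at most $p^{-j(r-2j-1)}$.

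Finally, apply Jensen's inequality to the average over the corner. The law of the corner has density at most $p^{j^2+2jK}$ with respect to its law under $u$. Since $j,K=o(r)$, the lemma follows.
\end{proof}

\begin{prop}[Low rank]\label{prop:low}
Let $A\in\g_m$ be balanced, and let $U$ be uniform with the same trace. Let $f=f_\le$ be real and invariant, with $K\le n^\gamma$ marks. For all fixed spread $(X,Y)$,
\[
\E f(A,X,Y)^2\le(1+e^{-\sqrt n})\,\E f(U,X,Y)^2.
\]
\end{prop}

Fix $(X,Y)$, and write $f=\sum_{\rank B\le r}\hat f(B)\psi(\tr BA)$. We may normalize so that $\sum_B|\hat f(B)|^2=1$. Then
\begin{equation}\label{eq:square}
\E f(A,X,Y)^2\le1+\sum_{\substack{C\ne0\\ \rank C\le2r}}|\E\psi(\tr CA)|\sum_B|\hat f(B)||\hat f(B-C)|.
\end{equation}
Let $s(C)$ be the rank of the bilinear form $v^\top Cv'$ on $X^\perp\times Y^\perp$, where $\perp$ refers to the dot product with the columns. Note that $\rank C\le s(C)+2K$. Put $\iota=2$ in the general case and $\iota=1$ in the orthogonal cases.

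\begin{lemma}[Overlap of frequencies]\label{lem:overlap}
If $\rank C\le2r$ and $s=s(C)$, then
\[
\sum_B|\hat f(B)||\hat f(B-C)|\le(2s+1)\,p^{-\iota s(m-10r)/2}.
\]
\end{lemma}

\begin{proof}
Put $\col(B)=BY^\perp+\Span X$ and $\row(B)=B^\top X^\perp+\Span Y$. These two spaces coincide in the orthogonal cases. Define
\[
t(B)=\dim\bigl(\col(B)\cap\col(C)\bigr)+\dim\bigl(\row(B)\cap\row(C)\bigr)-2K.
\]
Sylvester's inequality, applied to rank factorizations of the two forms, gives $s(B\pm C)\ge s(B)+s-t(B)$. Using this for $B$ and for $B-C$, we find
\begin{equation}\label{eq:tt}
t(B)+t(B-C)\ge2s.
\end{equation}

Let $h$ be uniform in the stabilizer of $(X,Y)$, and let $\rank B\le r$. Suppose that $t(hBh^{-1})\ge t$. Then there are $d=\lceil\iota t/2\rceil\le2r$ vectors from $\col(B)$ and $\row(B)$, independent as in Lemma \ref{lem:witt}, which the action of $h$ sends into $\col(C)$ and $\row(C)$ respectively. There are at most $(d+1)p^{d(3r+2K)}$ choices for these vectors and their images. Each choice has probability at most $p^{-d(m-K-d-1)}$. Since $\hat f$ is invariant under the stabilizer, we conclude that
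\[
\sum_{B:\,t(B)\ge t}|\hat f(B)|^2\le p^{-\iota t(m-10r)/2}.
\]
Now split the sum in the lemma according to $\min\{t(B),2s\}$, and use \eqref{eq:tt} with the Cauchy--Schwarz inequality.
\end{proof}

The \emph{weight} of a matrix is its number of nonzero entries.

\begin{lemma}[Counting frequencies]\label{lem:count}
Suppose that
\begin{equation}\label{eq:range}
\frac{(s+1)\alpha n}{80\log n}\le\omega\le n^{2-6\gamma}.
\end{equation}
The number of $C\in\g_m$ of weight $\omega$ with $\rank C\le2r$ and $s(C)=s$ is at most $p^{\iota sm/2}e^{o(\alpha\omega)}$, uniformly in $s$ and $\omega$.
\end{lemma}

\begin{proof}
Put $w=n^{1-4\gamma}$. Let $J$ be the set of indices whose row or column has more than $w$ nonzero entries. Then $|J|\le2\omega/w<\alpha n/8$, and $r\omega/w=o(\alpha\omega)$. There are therefore $e^{o(\alpha\omega)}$ choices for $J$ and for the block $C_{J\times J}$, which has rank at most $2r$.

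The block $C_0=C_{J^c\times J^c}$ has rank at most $s+2K$. It is determined by that many of its rows and columns, each with at most $w$ nonzero entries. By \eqref{eq:range}, it has $\exp(O((s+2K+1)w\log n))=e^{o(\alpha\omega)}$ possible values.

Let $b_1$ be the rank of the rows of $C_{J\times J^c}$ modulo the rows of $C_0$ and the restrictions to $J^c$ of the columns of $Y$. Given $b_1$, this block has at most $p^{mb_1+O(r|J|)}$ possible values. Define $b_2$ in the same way from the columns of $C_{J^c\times J}$, the columns of $C_0$, and $X$. In the orthogonal cases, $b_1=b_2$ and one block determines the other. So it remains to prove that $b_1+b_2\le s$.

Let $N_1$ consist of the vectors $v'\in Y^\perp$ supported on $J^c$ with $C_0v'=0$. The space $CN_1$ has dimension $b_1$ and is supported on $J$. It meets $\Span X$ trivially, because the marks are spread. Hence the form $v^\top Cv'$ has rank $b_1$ on $X^\perp\times N_1$. Similarly, it has rank $b_2$ on $N_2\times Y^\perp$, where $N_2$ consists of the vectors $v\in X^\perp$ supported on $J^c$ with $v^\top C_0=0$. It vanishes on $N_2\times N_1$. Its rank is therefore at least $b_1+b_2$.
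\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:low}]
Insert Lemma \ref{lem:overlap} into \eqref{eq:square}, and sort the matrices $C$ by $s=s(C)$ and by their weight $\omega$.

For $s\ge1$, there are at most $e^{sm/8}$ matrices with $\omega\le sm/(20\log n)$. Their total contribution is $e^{-\Omega(n)}$.

If $s=0$ and $C\ne0$, then $CY^\perp\subseteq\Span X$. So either some combination of the columns of $C$ is a nonzero element of $\Span X$, or all rows of $C$ lie in $\Span Y$. In both cases $\omega\ge\alpha n/8$.

All remaining $C$ thus satisfy the lower bound in \eqref{eq:range}. Suppose that $C$ has $\omega'$ nonzero off-diagonal entries. Rows whose only nonzero entry is diagonal are independent, so $\omega\le2\omega'+\rank C\le2\omega'+s+2K$. Hence $\omega'\ge\omega/4$, and \eqref{eq:bias} gives
\[
|\E\psi(\tr CA)|\le e^{-\kappa\alpha\omega/8}.
\]
There are at most $p^{4rm}$ matrices of rank at most $2r$, so the weights $\omega>n^{2-6\gamma}$ contribute at most $e^{-n}$. In the range \eqref{eq:range} we have $rs=o(\alpha\omega)$. By Lemma \ref{lem:count}, each pair $(s,\omega)$ in this range contributes at most $\exp(-\kappa\alpha\omega/8+o(\alpha\omega))$. Since $\alpha\omega\ge n^{3/4}$, the total is less than $e^{-\sqrt n}$.
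\end{proof}

\subsection{Proof of the bordering theorem}

\begin{proof}[Proof of Theorem \ref{thm:border}]
(a) First suppose that $K=0$, and assume only that $u(E)\le p^{-r/20}$. Take $f=\mathbf 1_E$ and $j=\lceil n^{11\gamma}\rceil$. The function $\Av_jf_>$ is constant on orbits. By Lemmas \ref{lem:tame} and \ref{lem:high}, every tame $A'$ satisfies
\[
|\Av_jf_>(A')|^2\le p^{(k+1)n-jr/2}\le p^{-n}.
\]
Replacing the border of $A$ by a uniform one gives a balanced matrix. So Jensen's inequality and Proposition \ref{prop:low} give $\E(\Av_jf_\le(A'))^2\le2p^{-r/20}$. By Lemma \ref{lem:tame} and Markov's inequality, we have
\begin{equation}\label{eq:smallborder}
\Av_jf(A')\le2p^{-r/80}
\end{equation}
with probability at least $1-\eta/10$.

The interior and the border of $A$ form a balanced marked matrix with $j$ marks. Apply Proposition \ref{prop:dom} to the function $\E_cf(A',b,c)$, multiplied by the indicator of \eqref{eq:smallborder}. Since $j\Lambda=o(r)$, we obtain
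\[
\P(A\in E)\le2p^{2j\Lambda-r/80}+\eta/5\le\eta/2.
\]

Now let $K\le n^\gamma$ and $u(E)\le p^{-r/10}$. Let $E_0$ be the set of matrices $A$ for which the proportion of marks with $(A,X,Y)\in E$ exceeds $p^{-r/20}$. It is invariant and has reference measure at most $p^{-r/20}$. By the case just proved and Proposition \ref{prop:dom},
\[
\P(z\in E)\le\eta/2+p^{2K\Lambda-r/20}+\eta/10\le\eta.
\]

(b) Let $\mathcal G$ be the event that the marks of $z'$ are spread and $|\Av_1f_>(z')|\le\eta$. By Lemma \ref{lem:high}, the second condition fails on an invariant set of reference measure at most $\eta^{-2}p^{-r/2}\le p^{-r/10}$. Part (a) and Lemma \ref{lem:gram} give $\P(\mathcal G^c)\le2\eta$.

If the marks of $z'$ are spread, then so are those of $z$. Apply Jensen's inequality, then Proposition \ref{prop:low} to the matrix with a uniform border, and then Lemma \ref{lem:gram}. This gives
\[
\E[(\Av_1f_\le)^2;\mathcal G]\le(1+e^{-\sqrt n})^2\|f_\le\|^2.
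\]
Hence $\E[\Av_1f;\mathcal G]\le1+e^{-\sqrt n}+\eta\le1+2\eta$.
\end{proof}

\subsection{Sign matrices and graphs}

\begin{proof}[Proof of Theorem \ref{thm:main}(ii)]
Condition on the diagonal, and define $z_\ell$ as before. For each of these marked matrices, $\tr A^2$ and the diagonal of $X^\top X$ are nonrandom. Let $u^\circ$ be the reference measure conditioned on these values. The value $x\cdot x=\beta$ of the border is also nonrandom. Define $\Av^\circ$ like $\Av_1$, but with the border uniform on the sphere $x\cdot x=\beta$.

The proof of part (i) applies with $u^\circ$ and $\Av^\circ$ in place of $u$ and $\Av_1$, once Theorem \ref{thm:border} is known in this form. Part (a) does not use regularity, and $u(E)\le u^\circ(E)$ for sets $E$ in the support of $u^\circ$. So only part (b) needs proof.

Let $f\ge0$ be invariant with $\E_{u^\circ}f^2\le1$. Put $F=pf$ on the support of $u^\circ$, and $F=0$ elsewhere. The sphere has density $(1+O(p^{-n/4}))/p$, and $\tr A^2=\tr A'^2\pm2\,x\cdot x+D^2$. Hence
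\[
\Av^\circ f(z')=(1+O(p^{-n/4}))\,\Av_1F(z').
\]
We have $\|F\|\le p$, so $F_>$ is handled exactly as before.

For $F_\le$, fix marks with the prescribed Gram diagonal. Let $Q(A)$ be $p$ times the indicator that $\tr A^2$ has its prescribed value. The form $\tr A^2$ is nondegenerate on $\g_m$. By Gauss sums, all Fourier coefficients of $Q-1$ are at most $p^{-m^2/5}$ in absolute value. The function $F_\le$ has at most $p^{2rm}$ frequencies. Averaging over uniform $A$ of the given trace, we therefore have $\E[QF_\le^2]\le(1+p^{-n})\E F_\le^2$, and
\[
\E F_\le^2=\E[QfF_\le]\le\E[Qf^2]^{1/2}\bigl((1+p^{-n})\E F_\le^2\bigr)^{1/2}.
\]
It follows that $\E F_\le^2\le(1+O(p^{-n}))\,\E_{u^\circ}[f^2\mid X]$.

The proof of Lemma \ref{lem:gram} uses regularity only for the diagonal of the Gram matrix. That lemma therefore holds here with $u^\circ$ in place of $u$. Together with Proposition \ref{prop:low}, it gives $\E[(\Av_1F_\le)^2;\mathcal G]\le1+O(e^{-\sqrt n})$. Part (b) follows as before.
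\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:graphs}]
By Theorem \ref{thm:main}(i), it suffices to treat a uniform symmetric matrix of trace zero. We use a standard orbit count; compare Bhargava--Gross \cite{BG}.

Let $\chi$ be squarefree and monic of degree $n$, and let $\mathcal R=\F[t]/(\chi)$. The nondegenerate symmetric forms on $\mathcal R$ for which $t$ is self-adjoint are $(v,v')\mapsto\mathrm{Tr}(\rho vv')$ with $\rho\in\mathcal R^\times$. The norm $\mathcal R^\times\to\F^\times$ is surjective, so exactly half of these forms are isometric to the dot product. Each of those has $|\mathrm O_n|$ isometries onto $\F^n$. Each symmetric matrix with characteristic polynomial $\chi$ arises from exactly $|\mathcal R^\times|$ such identifications. Hence there are $|\mathrm O_n|/2$ of these matrices.

Since $|\mathrm O_n|/2=(c_p+O(p^{-n/2}))\,p^{n(n-1)/2}$, each $\chi\in\mathcal F$ has probability $(c_p+O(p^{-n/2}))\,p^{1-n}$. This proves the formula. The last two claims follow from the classical counts $(1+o(1))p^{n-1}/n$ and $(1-p^{-1}+o(1))p^{n-1}$ for the irreducible and the squarefree monic polynomials with no $t^{n-1}$ term.
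\end{proof}

\begin{thebibliography}{99}

\bibitem{BG} M. Bhargava and B. Gross, \emph{Arithmetic invariant theory}, in Symmetry: Representation Theory and Its Applications, Birkh\"auser, 2014.

\bibitem{BGam} J. Bourgain and A. Gamburd, \emph{Uniform expansion bounds for Cayley graphs of $\mathrm{SL}_2(\mathbb F_p)$}, Ann. of Math. 167 (2008).

\bibitem{CY} G. Cheong and M. Yu, \emph{The distribution of the cokernel of a polynomial evaluated at a random integral matrix}, arXiv:2303.09125.

\bibitem{Eb} S. Eberhard, \emph{The characteristic polynomial of a random matrix}, Combinatorica 42 (2022).

\bibitem{FJSS} A. Ferber, V. Jain, A. Sah and M. Sawhney, \emph{Random symmetric matrices: rank distribution and irreducibility of the characteristic polynomial}, arXiv:2106.04049.

\bibitem{Fulman} J. Fulman, \emph{Random matrix theory over finite fields}, Bull. Amer. Math. Soc. 39 (2002).

\bibitem{GGMT} W. T. Gowers, B. Green, F. Manners and T. Tao, \emph{Marton's conjecture in abelian groups with bounded torsion}, arXiv:2404.02244.

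\bibitem{HS} J. Hansen and E. Schmutz, \emph{How random is the characteristic polynomial of a random matrix?}, Math. Proc. Cambridge Philos. Soc. 114 (1993).

\bibitem{Lee} J. Lee, \emph{Sharp threshold for universality of cokernels of random matrices over finite fields}, arXiv:2511.13070.

\bibitem{LMN} K. Luh, S. Meehan and H. H. Nguyen, \emph{Some new results in random matrices over finite fields}, arXiv:1907.02575.

\bibitem{LVW} N. Lvov and A. Van Werde, \emph{On the satisfaction frequency of spectral characterization conditions}, arXiv:2603.26932.

\bibitem{Mon} A. Montanari, \emph{Estimating random variables from random sparse observations}, European Trans. Telecommun. 19 (2008).

\bibitem{NW} H. H. Nguyen and M. M. Wood, \emph{Random integral matrices: universality of surjectivity and the cokernel}, Invent. Math. 228 (2022).

\bibitem{Odl} A. M. Odlyzko, \emph{On subspaces spanned by random selections of $\pm1$ vectors}, J. Combin. Theory Ser. A 47 (1988).

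\bibitem{SW} W. Sawin and M. M. Wood, \emph{The moment problem for random objects in a category}, arXiv:2210.06279.

\bibitem{Shen} J. Shen, \emph{Sharp threshold for universality of rational canonical forms over a finite field}, arXiv:2609.01413.

\bibitem{Tao} T. Tao, \emph{Sumset and inverse sumset theory for Shannon entropy}, Combin. Probab. Comput. 19 (2010).

\bibitem{Wood} M. M. Wood, \emph{The distribution of sandpile groups of random graphs}, J. Amer. Math. Soc. 30 (2017).

\end{thebibliography}

\end{document}
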